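\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\eps{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title{Boundary layer instability changes the inviscid limit\\ of rotating fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations for a rapidly rotating fluid between two flat no-slip walls, when the viscosity and the Rossby number vanish at the same rate. If the Ekman layers are stable, the limit is known to solve a damped Euler equation. We prove that this fails in the energy norm for fast flows. Two solutions may start from rest, under smooth convergent forces which agree to all orders in the viscosity, and have different strong limits. With no body force, every sufficiently fast uniform current along a channel has a continuum of inviscid limits. The proof rests on bounds for an Orr--Sommerfeld system up to its critical layer. They yield nonlinear waves in the Ekman layer whose friction differs from the laminar one. No spectral assumption or numerical computation is used.
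\end{abstract}

\section{Introduction}

\subsection{Position of the problem}

Boundary layers are unstable at large Reynolds numbers. For shear layers which are unstable for the Euler equations, Grenier and Nguyen obtained semigroup bounds which are uniform in the viscosity \cite{GN1}. They then proved that perturbations of arbitrarily high order in the viscosity can grow to order one in $L^\infty$ \cite{GN2}; see also \cite{Grenier,BG}. These instabilities are confined to a thin layer and have vanishing energy. As noted in \cite{GN2}, they do not prevent convergence in $L^p$ for finite $p$. The question behind them therefore remains: can the instability of a boundary layer change the limit flow itself?

By Kato's theorem \cite{Kato}, this is decided in a strip whose width is proportional to the viscosity. In this paper we answer the question in the classical case where the laminar layer has precisely this width, namely for rotating fluids. Let $\TT=\RR/2\pi\ZZ$ and $(x,y,z)\in\Omega=\TT^2\times(0,1)$. We consider
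\begin{equation}\label{NS}
\begin{gathered}
\partial_tu+u\cdot\nabla u+\frac2\eps\,e_3\times u-\eps\Delta u+\nabla p=f,\qquad \nabla\cdot u=0,\\
u_{\vert z=0}=u_{\vert z=1}=0,
\end{gathered}
\end{equation}
as $\eps\to0$. Any other fixed ratio between the viscosity and the Rossby number reduces to this one by a change of the unit of time.

\subsection{Ekman layers}

Identify horizontal vectors with complex numbers. An interior velocity $b$ is matched to the wall $z=0$ by Ekman's profile
\begin{equation}\label{Ekman}
b\,\bigl(1-e^{-(1+i)Z}\bigr),\qquad Z=z/\eps .
\end{equation}
The friction of the two layers leads to the two-dimensional limit equation
\begin{equation}\label{limit}
\partial_tu+u\cdot\nabla u+2u+\nabla p=\int_0^1(f_1,f_2)\,dz,\qquad\nabla\cdot u=0 .
\end{equation}
We refer to \cite{CDGG} for a general account. The Reynolds number of the layer is $|b|$ and does not depend on $\eps$.

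Convergence in $L^\infty_tL^2$ to the damped two-dimensional dynamics was proved by Grenier and Masmoudi \cite{GM}, Masmoudi \cite{Mas} and Desjardins, Dormy and Grenier \cite{DDG}, when the horizontal viscosity dominates the vertical one or when this Reynolds number is small. Rousset \cite{Rousset} replaced smallness by spectral stability of \eqref{Ekman}; see \cite{MR} for ill-prepared data.

At larger speeds, the instability of \eqref{Ekman} and its bifurcation to rolls have been computed numerically \cite{Lilly,INT}. Desjardins and Grenier \cite{DG} showed that spectral instability implies nonlinear instability inside the layer. Physically one expects that the friction law then changes. To our knowledge, no failure of \eqref{limit} has been proved.

\subsection{Main results}

The first theorem is an instability of the type found in \cite{GN2}, but of order one in the energy norm.

\begin{theorem}\label{theo-rest}
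There exist $T>0$, a force $f\in C^\infty([0,T]\times\overline\Omega)$ with zero spatial mean, and for all small $\eps$ two smooth solutions $u^\eps$, $\tilde u^\eps$ of \eqref{NS} on $[0,T]$, with forces $f^\eps$, $\tilde f^\eps$, such that the following holds.
\begin{itemize}
\item[(i)] $u^\eps(0)=\tilde u^\eps(0)=0$ and, for every $N$,
$$
\|f^\eps-f\|_{C^N}\to0,\qquad\|f^\eps-\tilde f^\eps\|_{C^N}=O(\eps^N).
$$
\item[(ii)] $u^\eps$ and $\tilde u^\eps$ are uniformly bounded and converge in $L^\infty(0,T;L^2(\Omega))$ to smooth two-dimensional flows $u$ and $\tilde u$.
\item[(iii)] $u$ solves \eqref{limit}, whereas $\tilde u$ does not. In particular $\tilde u\ne u$.
\end{itemize}
\end{theorem}

The second theorem involves no body force. It concerns the decay of a uniform current $Ue_2$ along a channel. Such a current is balanced by a pressure which is linear in $x$. We therefore allow a mean pressure gradient across the channel, determined by the absence of a net cross flow:
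\begin{equation}\label{flux}
f=0,\qquad p+G(t)\,x\ \hbox{ is periodic},\qquad\int_\Omega u_1=0 .
\end{equation}
The unknown multiplier $G$ does no work. Ekman's law predicts $U'=-2U$.

\begin{theorem}\label{theo-free}
There is $R_0$ with the following property. For every $U_0\ge R_0$ there exist $T>0$ and a compact interval $\mathcal I\subset(2,\infty)$ of positive length such that, for each $d\in\mathcal I$, there are smooth, uniformly bounded initial data with
$$
\|u_0^\eps-U_0e_2\|_{L^2}\le C\eps^{1/2},
$$
whose Leray solutions of \eqref{NS}, \eqref{flux} converge in $L^\infty(0,T;L^2(\Omega))$ to a smooth current $U(t)e_2$ satisfying
$$
U(0)=U_0,\qquad U'(0)=-d\,U_0 .
$$
The same is true for an interval $\mathcal I\subset(0,2)$.
\end{theorem}

Thus the stability hypotheses in the convergence theorems cannot be removed. Moreover, no other friction law can replace Ekman's, since the limits of the data and of the force do not determine the limit flow.

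Note that the forces in Theorem \ref{theo-rest} and the data in Theorem \ref{theo-free} depend on $\eps$. Rotation is essential to the proofs, and we do not settle the inviscid limit problem without it.

\subsection{Waves in the boundary layer}

We look for layers of the form $b+v_\infty e_3+v(\theta,Z)$. Here $b\in\RR^2$, $v_\infty\in\RR$, the profile $v$ decays as $Z\to\infty$, and $\theta=(k_1x+k_2y-\sigma t)/\eps\in\TT$. Set
$$
\bv=(v,\pi,v_\infty),\qquad\bp=(b,k,\sigma),\qquad\nabla_k=(k\,\partial_\theta,\partial_Z),\qquad\Delta_k=\nabla_k\cdot\nabla_k,
$$
and
\begin{equation}\label{def-N}
\cN(\bv,\bp)=\begin{pmatrix}
-\sigma\partial_\theta v+(b+v_\infty e_3+v)\cdot\nabla_kv+2e_3\times v-\Delta_kv+\nabla_k\pi\\
\nabla_k\cdot v\\
(b+v_\infty e_3+v)_{\vert Z=0}
\end{pmatrix}.
\end{equation}
Let $H^s_\beta=e^{-\beta Z}H^s(\TT\times\RR_+)$, where $s\ge2$ is an integer and $0<\beta<1$. Then $\cN$ is polynomial from $\cX\times\RR^5$ to $\cY$, where
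$$
\cX=(H^{s+2}_\beta)^3\times H^{s+1}_\beta\times\RR,\qquad\cY=(H^s_\beta)^3\times H^{s+1}_\beta\times H^{s+3/2}(\TT)^3 .
$$
Ekman's profile gives a zero $\bv^E(b)$ of $\cN$. We write $U=b_2$ and define the transport
$$
M(v)=\frac1{2\pi}\int_\TT\int_0^\infty v_1\,dZ\,d\theta .
$$
For $\bv^E(Ue_2)$ it equals $-U/2$.

\begin{theorem}\label{theo-wave}
For every large $U_*$ there are $\bp_*=(U_*e_2,k_*,\sigma_*)$, $\beta>0$, an element $\Phi=(e^{i\theta}\Phi_0(Z),0,0)$ with $\Phi_0\in C_c^\infty$, and a bounded linear map $\ell:\cX\to\CC$ with $\ell(\bv(\cdot+\theta_0))=e^{i\theta_0}\ell(\bv)$, such that the following holds.
\begin{itemize}
\item[(a)] The linearization in $(\bv,\mu)\in\cX\times\CC$ of the system
\begin{equation}\label{Grushin}
\cN(\bv,\bp)=\Re(\mu\Phi),\qquad\ell(\bv)=a
\end{equation}
is invertible at $\bv=\bv^E$, $\mu=0$, $\bp=\bp_*$. For small real $a$ and $\bp$ near $\bp_*$, the solution satisfies $\mu=a\,m(\bp,a^2)$, where $m(\bp,A)$ is analytic and $m(\bp_*,0)=0$.
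\item[(b)] At $(\bp_*,0)$, each of the pairs
$$
(\partial_Um,\ \partial_{k_1}m),\qquad(k\cdot\partial_km,\ \partial_\sigma m),\qquad(\partial_Am,\ \partial_\sigma m)
$$
is a basis of $\CC$ over $\RR$.
\item[(c)] For $b=Ue_2$ we have $M(v)=-U/2+a^2M_1(\bp,a^2)$, with $M_1$ analytic and $M_1(\bp_*,0)\ne0$. Either sign can be obtained by the choice of $\bp_*$.
\end{itemize}
\end{theorem}

The zeros of $m$ with $A>0$ are exact travelling waves. By elliptic regularity, the solutions of \eqref{Grushin} and the invertibility of its linearizations do not depend on $s$.

The instability is the inflectional one of three-dimensional layers \cite{GSW}. We detect it with Tollmien's neutral mode and the classical detour into the complex plane \cite{Lin}. In its critical layer the wave mixes the velocity component parallel to its crests. This changes the transport. Through the Coriolis force it also produces a logarithmically dominant term in the Landau coefficient.

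Sections \ref{sec-OS} and \ref{sec-waves} prove Theorem \ref{theo-wave}. Sections \ref{sec-free} and \ref{sec-rest} modulate the waves, in the manner of Howard and Kopell \cite{HK}, and couple them to the interior flow.

\section{The Orr--Sommerfeld system}\label{sec-OS}

Let $b=Ue_2$ and $k=-\kappa(\sin\gamma,\cos\gamma)$, that is $k/\kappa=-ie^{-i\gamma}$. The components of \eqref{Ekman} along $k$ and $ik$ are $UV$ and $UW$, where
$$
V+iW=e^{i\gamma}\bigl(e^{-(1+i)Z}-1\bigr).
$$
Consider a perturbation with components $U(\phi',w,-i\kappa\phi)e^{i\theta}$ in the directions $k$, $ik$, $e_3$. Put
$$
\nu=\frac1U,\qquad c=\frac\sigma{\kappa U},\qquad\lambda=\frac\nu{i\kappa},\qquad\Delta=\partial_Z^2-\kappa^2,\qquad\cT=V-c-\lambda\Delta .
$$
The linearized equations are
\begin{equation}\label{OS}
\begin{gathered}
\omega=\Delta\phi,\qquad\cT\omega=V''\phi+2\lambda w',\qquad\cT w=W'\phi-2\lambda\phi',\\
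\phi(0)=\phi'(0)=w(0)=0,
\end{gathered}
\end{equation}
with decay at infinity. The coefficients are entire, and hence so are the solutions. In this section and the next, $\lesssim$ denotes bounds which are uniform as $\nu\to0$.

\subsection{The inviscid neutral mode}

Let $0<\gamma<1$, $c_0=V(\gamma)$ and $\xi=Z-\gamma$. Then
$$
V-c_0=e^{-\gamma}(e^{-\xi}\cos\xi-1),\qquad K:=-\frac{V''}{V-c_0}=\frac{2\sin\xi}{e^\xi-\cos\xi}.
$$
The function $\log\cos\xi-\xi$ is concave on $[-1,0]$, positive at $-1$ and zero at $0$. Hence $Z=\gamma$ is the only zero of $V-c_0$ on $[0,\infty]$. In particular $c_0\neq V(0)=0$, and $K$ is analytic on $[0,\infty)$ and decays exponentially. Note that
$$
V'(\gamma)=W'(\gamma)=-e^{-\gamma},\qquad K(\gamma)=2 .
$$

\begin{lemma}\label{lem-Ray}
The Dirichlet operator $-\partial_Z^2-K$ on $\RR_+$ has a lowest eigenvalue $-\kappa_0(\gamma)^2<0$, with an eigenfunction $\phi_0>0$. Except on a discrete set of values of $\gamma$,
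\begin{equation}\label{gamma}
\frac d{d\gamma}\bigl(\kappa_0(\gamma)\cos\gamma\bigr)\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
The bounded function $g=(c_0-V)\mathbf 1_{Z>\gamma}$ satisfies $g''+Kg=e^{-\gamma}\delta_\gamma$. Let $g_R$ be $g$ cut off at distance $R$. The quadratic form of the operator is $O(1/R)$ on $g_R$. Its bilinear form on $g_R$ and a fixed test function $\chi$ equals $-e^{-\gamma}\chi(\gamma)$. So the form is negative on $g_R+\tau\chi$ for a suitable small $\tau$ and large $R$.

The lowest eigenvalue is simple, and therefore analytic in $\gamma$. For $\gamma=0$, the function $c_0-V$ is a positive solution on $(0,\infty)$, so the operator is nonnegative. Thus $\kappa_0\to0$ as $\gamma\to0$, and $\kappa_0\cos\gamma$ is not constant.
\end{proof}

From now on we fix $\gamma\ne\pi/8$ satisfying \eqref{gamma}. It may be taken on either side of $\pi/8$.

\subsection{Bounds on a complex contour}

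Choose $I=[\gamma-2r,\gamma+2r]\subset(0,\infty)$ on which $V'<0$. Let $\Gamma$ be obtained from $\RR_+$ by pushing $(\gamma-r,\gamma+r)$ slightly into the upper half plane, with a small slope. Then
$$
|V-c_0|\gtrsim1,\qquad\Im(V-c_0)\le0\qquad\hbox{on }\Gamma,
$$
and $K$, $\phi_0$ are holomorphic between $\RR_+$ and $\Gamma$. All norms in this subsection are taken on $\Gamma$. We let $c$ and $\gamma$ vary in small complex neighborhoods, and $\kappa$, $\nu$ in narrow sectors around $\RR_+$, with $|\kappa|\ge\kappa_0/2$ and $\nu$ small.

The equation $\cT f=0$ reads $f''=q^2f$, with $q^2=\kappa^2+i\kappa(V-c)/\nu$. Let $Q=(|\kappa|^2+|\kappa/\nu|)^{1/2}$. Then $|q|\approx Q$ and $\Re(q\,dZ)\gtrsim Q|dZ|$ along $\Gamma$. The Liouville--Green theorem \cite[Chapter 6, \S11]{Olver} provides solutions $q^{-1/2}e^{\pm\int q}(1+e_\pm)$ with
$$
|e_\pm|,\ |e_\pm'/q|\le\exp\Bigl(\int_\Gamma\bigl|q^{-1/2}(q^{-1/2})''\bigr|\,|dZ|\Bigr)-1\lesssim Q^{-1}.
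$$
Since $|\lambda|^{-1}\le Q^2$, the Dirichlet inverse $\cT^{-1}$ has a symmetric kernel $G$ which satisfies
\begin{equation}\label{Green}
|G(Z,Z')|+Q^{-1}|\partial_ZG(Z,Z')|\lesssim Q\,e^{-c_1Q|Z-Z'|}.
\end{equation}
Here $c_1>0$ may decrease from line to line. The decaying solution of $\cT\omega_b=0$, $\omega_b(0)=1$ satisfies
\begin{equation}\label{omegab}
|\omega_b|+Q^{-1}|\omega_b'|\lesssim e^{-c_1Q|Z|},\qquad\int_\Gamma e^{-\kappa Z}\omega_b=\frac1{q(0)+\kappa}+O(Q^{-2}).
\end{equation}
We also note that $|\lambda|Q\lesssim|\nu|^{1/2}$. For bounded $\kappa$,
\begin{equation}\label{compare}
\Bigl\|\cT^{-1}g-\frac g{V-c}\Bigr\|_{L^1}\lesssim|\nu|^{1/2}\|g\|_{W^{1,1}}.
\end{equation}
Indeed, with $g_1=g/(V-c)$, the difference equals $\lambda\cT^{-1}\Delta g_1-g_1(0)\omega_b$, and we integrate by parts once.

Let $\Delta^{-1}$ be the Dirichlet inverse on $\Gamma$. For $\phi\in W^{1,1}$, define successively
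\begin{equation}\label{def-K}
w=\cT^{-1}(W'\phi-2\lambda\phi'),\quad\ \omega=\cT^{-1}(V''\phi+2\lambda w')+\alpha\,\omega_b,\quad\ \cK\phi=\Delta^{-1}\omega .
\end{equation}
The constant $\alpha$ is chosen so that $(\cK\phi)'(0)=-\int_\Gamma e^{-\kappa Z}\omega=0$. The integrable solutions of \eqref{OS} are exactly the fixed points of $\cK$.

\begin{lemma}\label{lem-K}
In the operator norm of $W^{1,1}$, we have $\|\cK\|\lesssim|\kappa|^{-1}$. For bounded $\kappa$,
$$
\|\cK-\cK_0\|\lesssim|\nu|^{1/2},\qquad\cK_0=\Delta^{-1}\frac{V''}{V-c}.
$$
\end{lemma}

\begin{proof}
Let $\|\phi\|_{W^{1,1}}=1$. By \eqref{Green} and \eqref{omegab},
$$
\|\lambda w'\|_{L^1}\lesssim|\nu|^{1/2},\qquad|\alpha|\lesssim Q,\qquad\|\omega\|_{L^1}\lesssim1 .
$$
The explicit kernel of $\Delta^{-1}$ gives
$$
\|\Delta^{-1}g\|_{W^{1,1}}\lesssim\int_\Gamma\min(|\kappa|^{-1},|Z|)\,|g|\,|dZ| .
$$
This proves the first bound. It also shows that $\alpha\Delta^{-1}\omega_b=O(Q^{-1})$. The second bound then follows from \eqref{compare}.
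\end{proof}

At $(\kappa_0,c_0)$, the compact operator $\cK_0=-\Delta^{-1}K$ has the eigenvalue $1$, with eigenspace $\CC\phi_0$ and left eigenvector $g\mapsto\int_\Gamma K\phi_0g$. This eigenvalue is algebraically simple, because
$$
J:=\int_0^\infty K\phi_0^2=\int_0^\infty(\phi_0'^2+\kappa_0^2\phi_0^2)>0 .
$$
It continues to simple eigenvalues $\Lambda_0(\kappa,c,\gamma)$ of $\cK_0$ and $\Lambda(\kappa,c,\gamma,\nu)$ of $\cK$. Both are holomorphic. By Lemma \ref{lem-K} and Cauchy's estimates, $\Lambda-\Lambda_0$ and its derivatives with respect to $\kappa,c,\gamma,\log\nu$ are $O(|\nu|^{1/2})$. At the base point,
\begin{equation}\label{dLambda}
\partial_\kappa\Lambda_0=-\frac{2\kappa_0}J\int_0^\infty\phi_0^2,\qquad\partial_c\Lambda_0=\frac{D_0}J,\qquad D_0:=\int_\Gamma\frac{K\phi_0^2}{V-c_0}.
\end{equation}
The first derivative is real and nonzero. The second is not real, since $\Im D_0=-\pi K(\gamma)\phi_0(\gamma)^2/V'(\gamma)$.

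\begin{proposition}\label{prop-neutral}
For small $\nu>0$ there are real $\kappa,c$ with
$$
|\kappa-\kappa_0|+|c-c_0|\lesssim\nu^{1/2}
$$
for which \eqref{OS} has a one-dimensional space of solutions. There is no nonzero solution for $(j\kappa,c)$, $j\ge2$. In the variables $\bp$, each of the pairs $(\partial_U\Lambda,\partial_{k_1}\Lambda)$ and $(k\cdot\partial_k\Lambda,\partial_\sigma\Lambda)$ is independent over $\RR$.
\end{proposition}

\begin{proof}
By \eqref{dLambda} we can solve $\Lambda=1$ for real $(\kappa,c)$. Consider the harmonics $j\kappa$. For large $j$ we have $\|\cK\|<1$. For the finitely many other $j\ge2$, the operator $1-\cK_0$ is invertible at $(j\kappa_0,c_0)$, because $-\kappa_0^2$ is the lowest eigenvalue. Hence $1-\cK$ is invertible, uniformly in $\nu$.

The statement on the second pair follows from \eqref{dLambda}. For the first pair it suffices to consider $\Lambda_0$, with $\log U$ as a variable. Since $\Lambda_0(\kappa_0(\gamma),c_0(\gamma),\gamma)=1$, a real variation with $\dot\Lambda_0=0$ satisfies $\dot\kappa=\kappa_0'\dot\gamma$ and $\dot c=c_0'\dot\gamma$. If $k_2=-\kappa\cos\gamma$ is fixed, then \eqref{gamma} gives $\dot\gamma=\dot\kappa=\dot c=0$. If $\sigma=U\kappa c$ is also fixed, then $\dot U=0$, since $c_0\ne0$.
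\end{proof}

We now fix these values of $\kappa$ and $c$, so that $Q\approx\nu^{-1/2}$. We normalize the solution so that $\phi\to\phi_0$ in $W^{1,1}(\Gamma)$. By \eqref{def-K}, this convergence also holds in $C^1$ away from $Z=0$. Moreover $w\to W'\phi_0/(V-c_0)$ in $L^1(\Gamma)$, and
\begin{equation}\label{outer1}
|\phi|+|\phi'|+|w|+Q^{-1}|w'|\lesssim1,\qquad|\omega|\lesssim1+Qe^{-c_1Q|Z|}.
\end{equation}
The function $\zeta=\omega+K\phi$ solves
\begin{equation}\label{zeta}
\cT\zeta=(c_0-c)K\phi+2\lambda w'-\lambda\Delta(K\phi).
\end{equation}
The right side is $O(Q^{-1})$ on $\Gamma$. Hence
\begin{equation}\label{outer2}
|\zeta|+Q^{-1}|\zeta'|\lesssim Q^{-1}+Qe^{-c_1Q|Z|}.
\end{equation}

We shall also need the system transposed to \eqref{OS} for the bilinear pairing:
\begin{equation}\label{adjoint}
\begin{gathered}
\vartheta=\cT\psi,\qquad\Delta\vartheta=V''\psi+W'\eta+2\lambda\eta',\qquad\cT\eta=-2\lambda\psi',\\
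\psi(0)=\psi'(0)=\eta(0)=0 .
\end{gathered}
\end{equation}
It has a nonzero decaying solution, because \eqref{OS} has index zero (see Section \ref{sec-red}). The condition $\psi'(0)=0$ means $\int_\Gamma\omega_b\vartheta=0$, which gives $|\vartheta(0)|\lesssim Q^{-1}\|\vartheta\|_{W^{1,1}}$. By \eqref{Green} and \eqref{compare},
$$
\vartheta=\cK_0\vartheta+O(\nu^{1/2})\|\vartheta\|_{W^{1,1}}.
$$
We may therefore normalize the solution so that $\vartheta\to\phi_0$ in $W^{1,1}(\Gamma)$, and in $C^1$ away from $0$. Then
\begin{equation}\label{outer3}
\|\psi\|_{L^1\cap L^\infty}+Q\|\eta\|_{L^1\cap L^\infty}\lesssim1,\qquad\psi\to\frac{\phi_0}{V-c_0}\ \hbox{ in }L^1(\Gamma).
\end{equation}
Since $\phi_0(0)=0$, \eqref{Green} also gives $\int_\Gamma|\psi|\,Qe^{-c_1Q|Z|}|dZ|\to0$. Moving the integral to $\Gamma$ and using \eqref{outer2}, we obtain
\begin{equation}\label{def-D}
D:=\int_0^\infty(\psi\omega+\eta w)\,dZ\ \longrightarrow\ -D_0\notin\RR .
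\end{equation}

\subsection{Bounds in the critical layer}

The nonlinear terms contain complex conjugates, so we need bounds on the real interval $I$ as well. Let $\delta=\nu^{1/3}$ and $Y=V-c$, and let $Z_c\in I$ be the zero of $Y$. We write $\|\cdot\|$ for the norm of $L^2(I)$, and set
$$
[f]=\delta^{-1}\|(|Y|+\delta)f\|+\delta\|f'\|+\delta^2\|f''\| .
$$
Note that $\|f\|\le[f]$ and $\|f\|_{L^1(I)}\lesssim\delta^{1/2}[f]$.

\begin{lemma}\label{lem-Airy}
Let $\cT f=g_0+g_1$ on $I$, and put $f_1=g_1/(Y-i\delta)$. Then
$$
[f-f_1]\lesssim\delta^{-1}\|g_0\|+\delta^{-1/2}\Bigl(\|g_1\|_{H^2(I)}+\max_{\partial I}|f|\Bigr),
$$
and $\|\partial_Z^jf_1\|\lesssim\delta^{-j-1/2}\|g_1\|_{H^2(I)}$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Assume first that $f$ vanishes on $\partial I$. Let $h=\nu/\kappa\approx\delta^3$ and $g=Yf+ihf''$. Integrations by parts give
$$
h\|f'\|^2\le\|g\|\|f\|,\qquad\|f\|^2\lesssim\|Yf\|\|f'\|,
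$$
and
$$
\|Yf\|^2+h^2\|f''\|^2\le\|g\|^2+Ch\|f\|\|f'\| .
$$
Together they imply $[f]\lesssim\delta^{-1}\|g\|$. The term $h\kappa^2f$ can be absorbed, so $[f]\lesssim\delta^{-1}\|\cT f\|$.

In general, the bounds on $f_1$ are immediate. They show that $\cT f_1-g_1=i\delta f_1-\lambda\Delta f_1$ has norm $\lesssim\delta^{1/2}\|g_1\|_{H^2}$. We remove the boundary values of $f-f_1$ with multiples of cutoff functions $\chi$ of width $\delta$. These satisfy $\|\cT\chi\|\lesssim\delta^{1/2}$ and $[\chi]\lesssim\delta^{-1/2}$. The first case then applies.
\end{proof}

\begin{proposition}\label{prop-inner}
The functions $\phi$ and $\vartheta$ converge to $\phi_0$ in $H^2(I)$, and
\begin{equation}\label{inner}
[\zeta]+[\eta]\lesssim\delta^{1/2},\qquad\Bigl[w-\frac{W'\phi}{Y-i\delta}\Bigr]+\Bigl[\psi-\frac\vartheta{Y-i\delta}\Bigr]\lesssim\delta^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
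The endpoints of $I$ lie on $\Gamma$, so the boundary values are controlled by \eqref{outer1}, \eqref{outer2} and \eqref{outer3}.

Let $B=1+\|\phi\|_{H^2(I)}$. Lemma \ref{lem-Airy} gives the bound on $w$ with an extra factor $B$, and thus $\|w'\|\lesssim\delta^{-3/2}B$. The right side of \eqref{zeta} has norm $\lesssim\delta^{3/2}B$, so $[\zeta]\lesssim\delta^{1/2}B$. Now $\phi''=(\kappa^2-K)\phi+\zeta$ on $I$, and the Cauchy data of $\phi$ at an endpoint converge to those of $\phi_0$. Hence $B$ is bounded and $\phi\to\phi_0$ in $H^2(I)$.

Next let $B=1+\|\vartheta\|_{H^2(I)}$. The lemma gives the bound on $\psi$, and then the bound on $\eta$, with an extra factor $B$. It follows that $\|Y\psi-\vartheta\|\lesssim\delta^{1/2}B$. Since $V''=-K(Y+c-c_0)$, we get $\|\Delta\vartheta+K\vartheta\|\lesssim\delta^{1/2}B$, and we conclude as before.
\end{proof}

\section{Nonlinear waves}\label{sec-waves}

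We now prove Theorem \ref{theo-wave}. The parameter $\bp_*$ is given by Proposition \ref{prop-neutral} with $\nu=1/U_*$.

\subsection{Reduction to an amplitude equation}\label{sec-red}

Let $L$ be the differential of $\cN$ in $\bv$ at $(\bv^E,\bp_*)$. The terms containing $\bv^E$ are compact from $\cX$ to $\cY$. We claim that the remaining operator is invertible for small $\beta$.

On functions with zero mean in $\theta$, it is the Stokes operator plus skew-symmetric terms of lower order, and Poincar\'e's inequality holds. It is thus invertible for $\beta=0$, and hence for small $\beta$. On functions of $Z$ alone, the divergence determines $v_3$, the trace determines $v_\infty$, and the vertical equation determines $\pi$. The horizontal part is then found by inverting $-\partial_Z^2+2i$. This proves the claim. The last argument also shows that
\begin{equation}\label{mean}
\hbox{for every $b$, the differential at $\bv^E(b)$ is invertible on functions of $Z$ alone.}
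\end{equation}

So $L$ has index zero, and the same holds on each Fourier mode. The solutions of \eqref{OS} decay exponentially, since the operator at infinity is coercive. We take $\beta$ smaller than their decay rate. By Proposition \ref{prop-neutral}, the kernel and the cokernel of $L$ lie in the modes $e^{\pm i\theta}$ and have real dimension two. On these modes any divergence and trace can be lifted, so some $\Phi$ of the stated form lies outside the range. We choose $\ell$ equal to $1$ on the element of the kernel with stream function $U(\phi e^{i\theta}+\bar\phi e^{-i\theta})$.

The linearization of \eqref{Grushin} is then invertible. The symmetry $\theta\mapsto\theta+\pi$ shows that $\mu$ is odd in $a$ and that $M$ is even. This proves (a).

Suppose that a real variation of $(U,k,\sigma)$ satisfies $\dot m=0$ at $(\bp_*,0)$. The derivative $\partial_a\bv$ at $a=0$ solves the linearized equations with source $\Re(m\Phi)$. Differentiating in $\bp$ gives functions $\dot\phi,\dot w$ which solve the differentiated system \eqref{OS} with no source. They are therefore entire. On $\Gamma$, at the parameter $\bp_*+\tau\dot\bp$, we get
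$$
(1-\cK)(\phi+\tau\dot\phi)=O(\tau^2).
$$
Hence $\dot\Lambda=0$. By Proposition \ref{prop-neutral}, the first two pairs in (b) are bases.

\subsection{The mean flow}

In the frame $(k,ik)$, write the mean horizontal velocity at order $a^2$ as $U\nu^{-1}n$, with $n=n_1+in_2$. Averaging \eqref{Grushin} in $\theta$ gives
\begin{equation}\label{eq-n}
n''-2in=R',\qquad n(0)=0,
\end{equation}
where
$$
R=R_1+iR_2,\qquad R_1=-2\kappa\,\Im(\bar\phi\phi'),\qquad R_2=-2\kappa\,\Im(\bar\phi w).
$$
The limits of $\phi$ on $\RR_+$ and of $w$ outside $I$ are real. Hence $R_1\to0$ in $L^1(\RR_+)$ and $R_2\to0$ in $L^1(\RR_+\setminus I)$. On $I$, \eqref{inner} yields
\begin{equation}\label{conc}
\|(|Y|+\delta)R_2\|\lesssim\delta^{1/2}.
\end{equation}
Thus $R_2$ is bounded in $L^1$ and concentrates at $Z=\gamma$.

To find its mass, we write
$$
\int_I\bar\phi w=\bar\phi(Z_c)\int_Iw+\int_I\frac{\bar\phi-\bar\phi(Z_c)}Y\,Yw .
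$$
The last term has a real limit, because $Yw\to W'\phi_0$ in $L^2(I)$. The integral of $w$ can be moved to $\Gamma$. Its imaginary part tends to $-\pi\phi_0(\gamma)W'(\gamma)/V'(\gamma)=-\pi\phi_0(\gamma)$. Therefore
\begin{equation}\label{mass}
\rho_\nu:=\int_IR_2\ \longrightarrow\ \rho:=2\pi\kappa_0\phi_0(\gamma)^2>0 .
\end{equation}

Integrating \eqref{eq-n} against $1-e^{-(1+i)Z}$, we find
$$
\int_0^\infty n=\frac{1+i}{2i}\int_0^\infty R\,e^{-(1+i)Z}\,dZ\ \longrightarrow\ \frac{1+i}2\,\rho\,e^{-(1+i)\gamma}.
$$
We return to the frame $(e_1,e_2)$ by multiplying by $-ie^{-i\gamma}$. This gives
$$
\nu^2M_1(\bp_*,0)\ \longrightarrow\ \frac\rho2\,e^{-\gamma}(\cos2\gamma-\sin2\gamma).
$$
The limit is positive for $\gamma<\pi/8$ and negative for $\pi/8<\gamma<1$. This proves (c).

\subsection{The Landau coefficient}

Let $\phi_2,\omega_2,w_2$ be the coefficients of $a^2e^{2i\theta}$. They solve \eqref{OS} at wave number $2\kappa$, with the additional sources
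$$
F_1=\tfrac12(\phi\omega'-\phi'\omega),\qquad F_2=\tfrac12(\phi w'-\phi'w)
$$
in the equations for $\omega_2$ and $w_2$.

Suppose that $\dot A\,\partial_Am+\dot\sigma\,\partial_\sigma m=0$ with $\dot A,\dot\sigma$ real. We pair the first harmonic of \eqref{Grushin} with $(\psi,\eta)$ and obtain
\begin{equation}\label{Landau}
\dot c\,D=\dot A\,(\mathcal L_0+\mathcal L_2).
\end{equation}
Here $D$ is given by \eqref{def-D}, and
$$
\nu\mathcal L_0=\int_0^\infty\psi\,(n_1\omega-n_1''\phi)+\eta\,(n_1w-n_2'\phi),
$$
$$
\mathcal L_2=\int_0^\infty\psi\,(2\bar\phi'\omega_2+\bar\phi\omega_2'-\phi_2'\bar\omega-2\phi_2\bar\omega')+\eta\,(2\bar\phi'w_2+\bar\phi w_2'-\phi_2'\bar w-2\phi_2\bar w').
$$

\begin{proposition}\label{prop-Landau}
As $\nu\to0$,
$$
\nu\mathcal L_2=O(1),\qquad\nu\mathcal L_0=\Bigl(\frac{2\rho\,\phi_0(\gamma)^2}{V'(\gamma)}+o(1)\Bigr)\log\frac1\delta .
$$
\end{proposition}

With \eqref{def-D}, this shows that $(\mathcal L_0+\mathcal L_2)/D$ is not real for small $\nu$. Then \eqref{Landau} forces $\dot A=\dot c=0$, which completes the proof of Theorem \ref{theo-wave}.

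\begin{proof}
{\it Bounds on $\mathcal L_2$.} The sources are entire, so we may first work on $\Gamma$. We use \eqref{outer1}, \eqref{outer2} and $|\phi|\lesssim|Z|$. They give
$$
|F_1|\lesssim1+Qe^{-c_1Q|Z|},\qquad\|F_1\|_{L^1}\lesssim1,\qquad\|F_2\|_{L^1\cap L^\infty}\lesssim Q .
$$
Insert these sources in \eqref{def-K}. Since $|\lambda|Q^2\lesssim1$, we get $(1-\cK)\phi_2=O(1)$ in $W^{1,1}$. The operator $1-\cK$ is uniformly invertible at $2\kappa$. Hence, on $\Gamma$,
$$
|\phi_2|+|\phi_2'|\lesssim1,\qquad|w_2|+Q^{-1}|w_2'|\lesssim Q,\qquad|\omega_2|+Q^{-1}|\omega_2'|\lesssim1+Qe^{-c_1Q|Z|}.
$$
By \eqref{outer3}, the contribution of $\RR_+\setminus I$ to $\mathcal L_2$ is $O(Q)$.

On $I$, Proposition \ref{prop-inner} gives
$$
\|\omega\|_{H^1}+\|F_1\|\lesssim\delta^{-1/2},\qquad\|w\|_{H^1}+\|F_2\|\lesssim\delta^{-3/2}.
$$
Let $B=1+\|\phi_2\|_{H^2(I)}$. The function $\zeta_2=\omega_2+K\phi_2$ solves the analogue of \eqref{zeta}, with $F_1$ added. Lemma \ref{lem-Airy}, at wave number $2\kappa$, yields successively
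$$
\|w_2\|+\delta\|w_2'\|\lesssim\delta^{-5/2}+\delta^{-1/2}B,\qquad[\zeta_2]\lesssim\delta^{-3/2}+\delta^{1/2}B .
$$
As $B\lesssim1+\|\zeta_2\|$, we deduce
$$
B\lesssim\delta^{-3/2},\qquad\|\omega_2\|_{H^1}\lesssim\delta^{-5/2},\qquad\|w_2\|_{H^1}\lesssim\delta^{-7/2}.
$$
Finally $\|\psi\|\lesssim\delta^{-1/2}$ and $\|\eta\|\lesssim\delta^{1/2}$. So the contribution of $I$ is $O(\delta^{-3})=O(\nu^{-1})$.

\medskip
{\it Asymptotics of $\mathcal L_0$.} Since $R$ is bounded in $L^1$, \eqref{eq-n} shows that $n$ is bounded in $L^1\cap L^\infty$ and that $n'-R$ is bounded in $L^\infty$. In particular $n_1$ is uniformly Lipschitz. Moreover
$$
n_1''=R_1'-2n_2,\qquad R_1'=-2\kappa\,\Im(\bar\phi\zeta).
$$
It follows that $\RR_+\setminus I$ contributes $O(1)$ to $\nu\mathcal L_0$.

On $I$, the function $\psi-\vartheta/(Y-i\delta)$ is bounded in $L^1$ by \eqref{inner}. Hence
$$
\Bigl|\int_I\psi g\Bigr|\lesssim\|g\|_{W^{1,\infty}(I)}.
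$$
We also have $\|\psi\|\|\zeta\|\lesssim1$ and $\|\eta\|(\|w\|+\|R_2\|)\lesssim1$. Writing $\omega=\zeta-K\phi$, we see that every term of $\nu\mathcal L_0$ is bounded, except $2\int_I\psi\phi\,n_2$.

Let $H(Z)=\int_{\gamma-2r}^ZR_2$. Then $n_2-H$ is uniformly Lipschitz on $I$, and \eqref{conc} gives
$$
|H-\rho_\nu\mathbf 1_{Z>Z_c}|\lesssim\delta^{1/2}(|Y|+\delta)^{-1/2}.
$$
Therefore
$$
\nu\mathcal L_0=2\rho_\nu\int_{Z_c}^{\gamma+2r}\frac{\vartheta\phi}{Y-i\delta}\,dZ+O(1)=2\rho_\nu\frac{(\vartheta\phi)(Z_c)}{V'(Z_c)}\log\frac1\delta+O(1).
$$
We conclude with \eqref{mass} and Proposition \ref{prop-inner}.
\end{proof}

\section{Decay of a uniform current}\label{sec-free}

This section is devoted to Theorem \ref{theo-free}. We apply Theorem \ref{theo-wave} with $U_*=U_0$. From now on constants may depend on $U_*$.

\subsection{Choice of the wave}

By the third pair in (b), the equation $m=0$ determines $A$ and $\sigma$ as analytic functions of $(b,k)$. By the second pair, $k\cdot\partial_kA\ne0$. Fix $b=U_0e_2$ and move $k$ along the ray through $k_*$. Then $A$ takes all small positive values, and each of them gives a travelling wave. By (c), the number
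$$
d=-\frac{4M(v)}{U_0}=2-\frac{4AM_1}{U_0}
$$
covers an interval with endpoint $2$, on the side determined by the sign of $M_1$. Let $\mathcal I$ be a compact subinterval which does not contain $2$. Fix $d\in\mathcal I$ and the corresponding wave, and replace its wave vector by a nearest point $k$ of $\eps\ZZ^2$. The bounds below are uniform in $d$ and $\eps$.

Consider the problem
$$
\cN(\bv,b,k,\sigma)=(g,0,0),\qquad\Im\ell(\bv)=0,
$$
for the unknown $\by=(\bv,\sigma)$. By (a), it reduces to the equation $\mu=0$ for the real unknowns $(a,\sigma)$. At the wave, the derivatives of $\mu$ are $2a^2\partial_Am$ and $a\,\partial_\sigma m$, which are independent over $\RR$. We obtain an analytic solution map $\by=\mathcal S(b,g)$. It extends holomorphically to a complex ball around $(U_0e_2,0)$. The divergence and trace conditions force $v_\infty=0$.

\subsection{An exponentially accurate solution}

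The equations are invariant under the reflection $z\mapsto1-z$, $u_3\mapsto-u_3$. We look for
\begin{equation}\label{ansatz-free}
u^{app}=b(t)+v\Bigl(t,\frac{k_1x+k_2y-\int_0^t\sigma}\eps,\frac z\eps\Bigr)+\hbox{the reflected layer}.
\end{equation}
Up to exponentially small terms, the flux condition is $b_1+2\eps M(v)=0$. The interior equation along $e_2$ is $U'+2b_1/\eps=0$, and the one along $e_1$ defines $G$. We must thus solve
\begin{equation}\label{slow}
b=\Bigl(-2\eps M(v),\ U_0+4\int_0^tM(v)\Bigr),\qquad\by=\mathcal S(b,-\eps\partial_tv).
\end{equation}

Start from $\by_0=\mathcal S(U_0e_2,0)$. Given $\by_j$, define $b_j$ and $\by_{j+1}$ by using $v_j$ in the right sides of \eqref{slow}. Let $t_0$ be small, let $J_\eps=\lfloor t_0^2/\eps\rfloor$, and let $\|\cdot\|_j$ be the supremum norm on the complex disc $|t|<t_0(2-j/J_\eps)$. We have $\|\by_1-\by_0\|_1\le C(t_0+\eps)$. For $1\le j<J_\eps$, Cauchy's estimate gives
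$$
\|\by_{j+1}-\by_j\|_{j+1}\le C\Bigl(\eps+t_0+\frac{\eps J_\eps}{t_0}\Bigr)\|\by_j-\by_{j-1}\|_j\le\frac12\|\by_j-\by_{j-1}\|_j .
$$
The same bounds keep the arguments of $\mathcal S$ within $C(t_0+\eps)$ of $(U_0e_2,0)$, so the iteration is well defined. The last iterate is real for real $t$. It solves \eqref{slow} on $|t|\le t_0/2$ up to $O(e^{-c_2/\eps})$ for some $c_2>0$, and its time derivatives are bounded there.

Insert this iterate in \eqref{ansatz-free}. The interaction of the two layers, their traces on the opposite walls and the error in the flux are exponentially small. The normal traces have zero mean. After an exponentially small divergence-free correction, $u^{app}$ satisfies the boundary and flux conditions exactly. It solves the momentum equation up to $O(e^{-c_2/\eps})$ in $L^2$, with a smaller $c_2$. Moreover
$$
|u^{app}|+\eps|\nabla u^{app}|\le C_0,\qquad\|u^{app}-b\|_{L^2}\le C\eps^{1/2}.
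$$

\subsection{Passage to the limit}

Let $u^\eps$ be any Leray solution with initial value $u^{app}(0)$. Neither the Coriolis force nor the multiplier $G$ does work on $u^\eps-u^{app}$. The usual relative energy inequality gives
$$
\|u^\eps(t)-u^{app}(t)\|_{L^2}\le Ce^{(C_0t-c_2)/\eps}.
$$
This tends to zero on $[0,T]$ if $T<\min(t_0/2,c_2/C_0)$.

By \eqref{slow}, $b$ converges uniformly to $U(t)e_2$, where $U(0)=U_0$ and $U'=4M(\mathcal S(Ue_2,0))$. In particular $U'(0)=-dU_0$. Theorem \ref{theo-free} is proved.

\section{Flows starting from rest}\label{sec-rest}

We turn to Theorem \ref{theo-rest}. The wave is now switched on and off in a bounded region of the $(t,x)$ plane. We fix $U_*$ as in Theorem \ref{theo-wave}, and take $T=4$.

It suffices to prove (i) for each fixed $N$, with $f$, $u$, $\tilde u$ independent of $N$. One then lets $N$ grow slowly as $\eps\to0$. All expansions below are truncated at an order $N'$ much larger than $N$. We call a family of functions {\it tame} if each of its derivatives is bounded by a power of $|\log\eps|$.

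\subsection{Modulated layers}

Let $k_2$ be a nearest point of $\eps\ZZ$ to $k_{*,2}$. Given functions $U(t,x)$ and $S(t,x)$, set
$$
\theta=\frac{k_2y+S(t,x)}\eps,\qquad\bp=\bigl(Ue_2,\ (\partial_xS,k_2),\ -\partial_tS\bigr).
$$
Insert $Ue_2+v_\infty e_3+v(t,x,\theta,z/\eps)$ in \eqref{NS}. The terms which contain $v$ or $\pi$ cancel if
\begin{equation}\label{modulated}
\cN(\bv,\bp)+\eps\,(\mathcal E,\ \partial_xv_1,\ 0)=0,
\end{equation}
where
$$
\mathcal E=\partial_tv+v_1\partial_x(v+Ue_2+v_\infty e_3)+\partial_x\pi\,e_1-\bigl(2k_1\partial_\theta\partial_x+(\partial_xk_1)\partial_\theta+\eps\partial_x^2\bigr)v .
$$

By \eqref{mean}, for any $U$ this system has a unique formal solution in powers of $\eps$ which starts with $\bv^E$ and does not depend on $\theta$. We call it the laminar expansion.

Now let $\bp(t,x)$ be close to $\bp_*$, and let $a(t,x)$ be small and real. Replace the right side of \eqref{modulated} by $\Re(\mu\Phi)$, and impose $\ell(\bv)=a$. By Theorem \ref{theo-wave}(a), there is a unique formal solution
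$$
\bv=\sum_{j\ge0}\eps^j\bv_j,\qquad\mu=a\,m(\bp,a^2)+\sum_{j\ge1}\eps^j\mu_j,
$$
where $\bv_0$ is the solution of \eqref{Grushin}. Each $\bv_j$ and $\mu_j$ is a polynomial in the derivatives of $(\bp,a)$, with coefficients which are smooth in $(\bp,a)$. When $a$ and its derivatives vanish, uniqueness gives the laminar expansion and $\mu_j=0$. For $a>0$ we may therefore write
$$
\mu_j=a\,m_j,
$$
where $m_j$ is a polynomial in the derivatives of $\bp$ and $\log a$, again with smooth coefficients.

\subsection{Choice of the amplitude and of the phase}

Let $\mathcal D$ be the disc $(t-3)^2+x^2<1/4$. Define
$$
\varrho=\bigl(\tfrac14-(t-3)^2-x^2\bigr)^{-1}\ \hbox{ on }\mathcal D,\qquad\varrho=+\infty\ \hbox{ elsewhere}.
$$
Let $g$ be smooth and nondecreasing, with $g(\tau)=\tau$ for $\tau\le1$ and $g$ constant for $\tau\ge2$. For a small fixed $a_0>0$, put
$$
a=a_0\exp\bigl(-L_\eps\,g(\varrho/L_\eps)\bigr),\qquad L_\eps=(\log\eps)^2 .
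$$
Then $\log a$ is tame. Moreover $a-a_0e^{-\varrho}$ is $O(\eps^j)$ in $C^j$ for every $j$.

We choose $U$ and $S$ on the strip $|x|\le1$ so that
\begin{equation}\label{eikonal}
m(\bp,a^2)+\sum_{j\ge1}\eps^jm_j=0
\end{equation}
up to order $N'$. By the first pair in Theorem \ref{theo-wave}(b), the leading equation is equivalent to
$$
U=\mathcal U(\partial_tS,k_2,a^2),\qquad\partial_xS=\mathcal H(\partial_tS,k_2,a^2),
$$
for some smooth functions $\mathcal U$, $\mathcal H$. The second relation is a Hamilton--Jacobi equation in which $x$ plays the role of time. We solve it by characteristics, with $S=-\sigma_*t$ at $x=0$. If $a_0$ is small, the solution is smooth on the whole strip and $\bp$ stays close to $\bp_*$. This leading term converges in $C^\infty$ on compact sets as $\eps\to0$.

The coefficients $U_j,S_j$ of $\eps^j$ must satisfy
$$
\partial_Um\;U_j+\partial_{k_1}m\;\partial_xS_j-\partial_\sigma m\;\partial_tS_j=r_j,
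$$
where $r_j$ is tame and known from the previous steps. Solving for $U_j$ and $\partial_xS_j$ leaves a linear transport equation for $S_j$, which has a tame solution. This gives \eqref{eikonal}. Hence \eqref{modulated} holds on the strip, up to $\eps^{N'}$ times a tame function.

Outside $\mathcal D$, our layer differs from the laminar expansion by less than any power of $\eps$. We keep $U$ unchanged on a neighborhood of $\overline{\mathcal D}$. With cutoff functions, we extend it to $[0,4]\times\TT$ so that it vanishes for $t\le1$ and has zero mean in $x$. We use the laminar expansion away from $\mathcal D$, and glue the two expansions just outside $\mathcal D$. Then \eqref{modulated} holds everywhere with the same accuracy.

Let $M=M(v)$, and let $\widetilde M$ be $M$ minus its mean in $x$. Averaging the divergence and trace conditions gives
$$
v_\infty=-\eps\,\partial_x\widetilde M,
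$$
again with the same accuracy. As $\eps\to0$, $U$ and $M$ converge in $C^\infty$ to limits $U^0$ and $M^0$ which do not depend on $N'$. By Theorem \ref{theo-wave}(c),
\begin{equation}\label{defect}
M^0=-U^0/2+E,\qquad E\ne0\ \hbox{ on }\mathcal D,\qquad E=0\ \hbox{ elsewhere}.
\end{equation}

\subsection{The solution with waves}

Let $\chi(z)$ be smooth, equal to $1$ near $0$, with $\chi(1-z)=-\chi(z)$. Define the divergence-free interior flow and its pressure by
$$
u^{int}=\bigl(\eps\chi'\widetilde M,\ U,\ -\eps\chi\,\partial_x\widetilde M\bigr),\qquad\partial_xp^{int}=2U/\eps .
$$
The pressure is periodic, since $U$ has zero mean. This pair solves the momentum equation with a force
$$
F^\eps=\bigl(\partial_tU+2\chi'\widetilde M\bigr)e_2+\eps\times\hbox{tame}.
$$
Let $f$ be the limit of $F^\eps$ in $C^\infty$. It has zero spatial mean.

We add to $u^{int}$ the layer and its reflection. If $N'$ is large enough, the errors in the momentum equation, the divergence and the boundary values are $O(\eps^{N+5})$ in $C^{N+5}$. We remove the last two by solving a steady Stokes problem at each time. The result $\tilde u^\eps$ is an exact smooth solution of \eqref{NS}, with a force $\tilde f^\eps=F^\eps+O(\eps^N)$ in $C^N$. It vanishes for $t\le1$ and is uniformly bounded. It converges in $L^\infty_tL^2$ to $\tilde u=U^0e_2$.

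Since $\int_0^1\chi'=-2$, \eqref{defect} gives
$$
\partial_tU^0+2U^0-\int_0^1f_2\,dz=4\Bigl(E-\frac1{2\pi}\int_\TT E\,dx\Bigr).
$$
The right side is not identically zero and does not depend on $y$, so it cannot be absorbed by a periodic pressure. Hence $\tilde u$ does not solve \eqref{limit}.

\subsection{The laminar solution}

It remains to construct the usual Ekman expansion \cite{GM,Rousset} for the same force $F^\eps$. This force is tame, independent of $y$, invariant under the reflection, and zero for $t\le1$. We seek
$$
\sum_{j\ge0}\eps^j\Bigl\{(\eps\partial_z\Psi_j,\ U_j,\ -\eps\partial_x\Psi_j)(t,x,z)+(\Re q_j,\ \Im q_j,\ \eps h_j)(t,x,Z)+\hbox{reflected layer}\Bigr\},
$$
with new coefficients $U_j$. Here $\Psi_j$ is odd about $z=1/2$, $h_j=\int_Z^\infty\partial_x\Re q_j$, and the interior pressure is $\sum\eps^{j-1}P_j$. The pressure in the layer is found by integrating the vertical equation in $Z$.

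At step $j$ we must solve
$$
\partial_xP_j-2U_j=r_1,\qquad\partial_zP_j=r_2,\qquad\partial_tU_j+2\partial_z\Psi_j=r_3,
$$
and
$$
-\partial_Z^2q_j+2iq_j=r_4,\qquad(q_j+iU_j)_{\vert z=0}=r_5,\qquad\Psi_{j\vert z=0}=\int_0^\infty\Re q_j\,dZ+C_j(t).
$$
The terms $r_1,\dots,r_5$ are determined by $F^\eps$ and the previous steps, and $r_4$ decays exponentially in $Z$.

The first two equations determine $U_j$ up to a function $\overline U_j(t,x)$ with zero mean. The last three give $\Psi_{j\vert z=0}=-\overline U_j/2+C_j(t)$ up to known terms. The third equation then determines $\Psi_j$, provided its integral in $z$ holds:
$$
\partial_t\overline U_j+2\overline U_j=4C_j(t)+\hbox{known terms}.
$$
We choose $C_j$ so that the right side has zero mean, and solve with zero initial value. All the coefficients are tame and vanish for $t\le1$. For $j=0$, the known term is $\int_0^1F_2^\eps\,dz$.

Truncating and correcting as above, we obtain an exact, uniformly bounded solution $u^\eps$ which starts from rest, with a force $f^\eps=F^\eps+O(\eps^N)$ in $C^N$. It converges in $L^\infty_tL^2$ to the solution $u$ of \eqref{limit} with force $f$. This ends the proof of Theorem \ref{theo-rest}.

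\end{document}
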